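\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}

\theoremstyle{plain}
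\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Positive surface subgroups of cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cocompact lattice in a simple Lie group with a $\Theta$-positive structure contains the image of a Zariski dense $\Theta$-positive representation of a closed surface group.

In particular, every cocompact lattice in a split real simple group, such as $\SL(n,\R)$, contains a Hitchin surface subgroup, and every cocompact lattice in a simple Hermitian group of tube type contains a maximal one.

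More precisely, every positive representation of a compact surface with boundary into the lattice, with loxodromic boundary holonomy, extends to a positive representation of a closed surface into the same lattice. For $\PSL(2,\R)$ this is a theorem of Scott.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Every cocompact lattice in $\SL(2,\R)$ is, up to finite index, the fundamental group of a closed surface. This fact ties arithmetic groups to hyperbolic geometry and to the topology of surfaces. It is visible on the real projective line, whose cyclic order is that of the circle at infinity of the surface.

Many Lie groups of higher rank also preserve a cyclic order. Alessandrini, Berenstein, Retakh, Rogozinnikov and Wienhard \cite{ABRRW} write $\Sp(2n,\R)$, $\UU(n,n)$ and $\SO^*(4n)$ as groups $\Sp_2(A,\sigma)$ over a Hermitian algebra. The projective line then becomes the space of isotropic $A$-lines, and the order comes from the cone $A^\sigma_+$. This is an instance of the $\Theta$-positivity of Guichard and Wienhard \cite{GW}, which exists for four families of simple groups: split groups, Hermitian groups of tube type, the groups $\SO(p,q)$ with $2\le p<q$, and the exceptional groups with restricted root system $F_4$. Representations of closed surface groups that respect the order are called $\Theta$-positive. They include Hitchin and maximal representations, they are Anosov \cite{GLW}, and they fill connected components of the representation variety \cite{BGLPW}.

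Our aim is to show that the link between lattices and closed surfaces persists in all these groups.
\begin{enumerate}
\item We prove that every cocompact lattice contains a Zariski dense $\Theta$-positive closed surface subgroup.
\item We prove that every positive surface with boundary in the lattice is part of a closed one.
\item As an application we obtain Hitchin subgroups in all cocompact lattices of split simple groups, and maximal subgroups in all cocompact lattices of simple groups of tube type.
\item The results hold for irreducible cocompact lattices in semisimple groups, as soon as one simple factor has a $\Theta$-positive structure.
\end{enumerate}

Kahn and Markovic \cite{KM1} found surface subgroups in all cocompact lattices of $\SL(2,\CC)$. Hamenst\"adt \cite{Ham} treated the groups of rank one other than $\SO(2m,1)$, and Kahn and Rao \cite{KR} treated $\SO(2m,1)$. In higher rank, Kahn, Labourie and Mozes \cite{KLM} constructed Anosov surface subgroups under a \emph{flip assumption}, which holds in particular for complex groups. It requires that one side of a geodesic in a totally geodesic hyperbolic plane can be turned continuously into the other side. In a positive structure the two sides lie in different connected components. So this method does not produce positive surfaces, and it does not apply to split groups.

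Positive surface subgroups have been found in particular lattices by arithmetic means: by Long, Reid and Thistlethwaite in $\SL(3,\Z)$ \cite{LRT}, by Long and Reid in some cocompact lattices of $\SL(3,\R)$ \cite{LR}, and by Audibert in large families, which include all cocompact lattices of $\Sp(2n,\R)$ \cite{Aud1,Aud2}. These constructions deform explicit triangle groups or bend arithmetic Fuchsian subgroups. A general lattice offers no such starting point. For the lattices of $\SL(p,\R)$ that come from division algebras of odd prime degree $p$ over $\Q$, we know of no earlier construction of any surface subgroup.

The precise statements are as follows.

\subsection{Closed positive surfaces in lattices}
Throughout, $G$ is a connected semisimple real Lie group with trivial center and without compact factors. A \emph{positive structure} on $G$ is a choice of $\Theta$-positive structures on one or more of its simple factors. It determines a flag variety $\F$ and a notion of positive tuples in $\F$, which we recall in Section~\ref{sec:pos}. An element of $G$ is \emph{loxodromic} if it has an attracting and a repelling fixed point in $\F$, transverse to each other.

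Let $S$ be a closed connected oriented surface of genus at least two. Following \cite{GLW}, we call $\rho\colon\pi_1S\to G$ \emph{positive} if there is a $\rho$-equivariant map from a non-empty invariant subset of $\partial_\infty\pi_1S$ to $\F$ that sends cyclically ordered tuples to positive tuples. Such a map is injective, hence so is $\rho$.

\begin{theorem}\label{thm:exist}
Let $G$ have a positive structure and let $\Gamma<G$ be an irreducible cocompact lattice. Then there are a closed surface $S$ and a positive representation $\rho\colon\pi_1S\to\Gamma$ with Zariski dense image. The image can be chosen to contain a non-trivial power of any given loxodromic element of $\Gamma$.
\end{theorem}

We deduce this from an extension theorem. A \emph{positive surface in $\Gamma$} is a compact connected oriented surface $\Sigma$ with non-empty boundary and $\chi(\Sigma)<0$, together with a homomorphism $\pi_1\Sigma\to\Gamma$ such that the boundary elements are loxodromic and their fixed flags form a positive family (Definition~\ref{df:surface}).

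\begin{theorem}\label{thm:close}
Let $G$ and $\Gamma$ be as in Theorem~\ref{thm:exist}, and let $(\Sigma,\rho)$ be a positive surface in $\Gamma$. Then $\Sigma$ is one of the parts of a closed surface $S$ cut along disjoint simple closed curves, in such a way that $\rho$ extends to a positive representation $\pi_1S\to\Gamma$.
\end{theorem}

For a torsion-free lattice in $\PSL(2,\R)$ this is Scott's theorem that an immersed surface with geodesic boundary embeds in a finite cover \cite{Sco}.

\subsection{Hitchin and maximal surface subgroups}
For the two best known families, Theorem~\ref{thm:exist} reads as follows.

\begin{theorem}\label{thm:classical}
Let $G$ be simple and let $\Gamma<G$ be a cocompact lattice.
\begin{enumerate}
\item If $G$ is split, then $\Gamma$ contains the image of a Zariski dense Hitchin representation.
\item If $G$ is Hermitian of tube type, then $\Gamma$ contains the image of a Zariski dense maximal representation.
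\end{enumerate}
\end{theorem}

Unless $G=\PSL(2,\R)$, these subgroups have infinite index, so they are thin.

\begin{rem}
Cocompactness cannot simply be dropped, as $\PSL(2,\Z)$ shows, and we do not treat non-uniform lattices of higher rank. In contrast to \cite{KM1,KLM}, our surfaces are not claimed to be close to totally geodesic ones.
\end{rem}

\subsection{The cone of boundaries}
We build pairs of pants from two ideal triangles and count them by exponential mixing, as in \cite{KM1,KLM}. The pants on the left and on the right of a closed curve then balance up to an exponentially small error. The difficulty is to remove this error. It also arises in the proof of the Ehrenpreis conjecture \cite{KM2}, where it is overcome by an effective computation of the homology of good pants.

We take a different route. Positive surfaces can be glued with arbitrary twists, so only the convex cone $\cP$ spanned by their boundaries matters. We show that $\cP$ is a linear subspace, in three steps.
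\begin{itemize}
\item A cuff of length $t$ can be exchanged, through a positive surface, for at most $t$ curves from a fixed finite set. This moves the error into a fixed finite-dimensional space, where it still tends to zero.
\item Two copies of any positive surface are contained in a union of random pants. So the given surface occurs in the almost balanced family with a weight that is bounded below.
\item A finite-dimensional convex cone whose closure is a subspace is itself a subspace.
\end{itemize}
Cones of immersed surfaces were used by Calegari \cite{Cal}, and rational solutions of matching equations were used by Bowen \cite{Bow} to find free subgroups of lattices.

\medskip
\noindent
{\bf Structure of the paper:} Section~\ref{sec:pos} collects the properties of positive tuples. In Section~\ref{sec:surf} we define positive surfaces and construct them from polygons and crowns. Section~\ref{sec:finite} contains the reduction to finitely many curves, and Section~\ref{sec:pants} the count of pants. Theorems~\ref{thm:close} and~\ref{thm:exist} are proved in Section~\ref{sec:close}. In Section~\ref{sec:ex} we specialize to Hermitian and split groups.

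\section{Positive structures}\label{sec:pos}
In this section we derive what we need about positivity from one theorem of Guichard and Wienhard. The statements are essentially those of \cite{GW,GLW}. We include the short proofs because we keep track of orientations.

\subsection{Main definitions}
Consider a subgroup $\PSL(2,\R)\subset G$ and its elements
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Then $w^2=\Id$ and $wa_t=a_{-t}w$. The Lie algebra of $G$ is graded, $\g=\bigoplus_{k\in\Z}\g_k$, where $\Ad(a_t)$ acts on $\g_k$ by $e^{kt}$. Let $L$ be the centralizer of $\{a_t\}$. It has finitely many connected components. We set
$$U:=\exp\Big(\bigoplus_{k>0}\g_k\Big),\qquad P:=LU,\qquad \F:=G/P.$$
We write $\infty:=P\in\F$ and $0:=w\infty$. The stabilizer of the pair $(\infty,0)$ is $L$. Two flags are \emph{transverse} if they form a pair in the $G$-orbit of $(\infty,0)$. This relation is open and symmetric.

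The map $u\mapsto u\cdot0$ identifies $U$ with the open dense set of flags transverse to $\infty$, and we always use this identification. The group $L$ acts on this set by conjugation. The $\PSL(2,\R)$-orbit of $\infty$ is a circle $\R\cup\{\infty\}$, in which $t\in\R$ stands for $n_t\cdot0$.

Let $U^\times\subset U$ be the set of flags transverse to both $\infty$ and $0$. Then $u,v\in U$ are transverse if and only if $u^{-1}v\in U^\times$. Let $U^+$ be the connected component of $U^\times$ that contains the positive real numbers.

\begin{fact}[\cite{GW}, see also \cite{GLW}]\label{fact:GW}
Let $G$ be simple with a $\Theta$-positive structure, and let $\PSL(2,\R)\subset G$ be the $\Theta$-principal subgroup. Then $P$ is the parabolic subgroup $P_\Theta$, and $U^+$ is the positive semigroup $U_\Theta^{>0}$. In particular $U^+U^+\subset U^+$.
\end{fact}

From now on $G$ has a positive structure, and $\PSL(2,\R)$ is embedded diagonally in the chosen factors as the $\Theta$-principal subgroup. The other factors lie in $L$. Since $U^+$ is a semigroup,
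$$u<v\quad:\Longleftrightarrow\quad u^{-1}v\in U^+$$
is a left invariant strict partial order on $U$.

Let $J$ be the involutive automorphism of $G$ that acts on $\g_k$ by $(-1)^k$. It fixes $w$ and every element of $L$, and it preserves Haar measure. It acts on $\F$, and on the circle by $t\mapsto-t$. We have
\begin{equation}\label{eq:opp}
(U^+)^{-1}=w\cdot U^+=J(U^+),
\end{equation}
because each of these sets is the component of $U^\times$ containing the negative real numbers. In particular $J$ reverses the order.

\subsection{Positive tuples}
\begin{df}
A $k$-tuple of flags, $k\ge3$, is \emph{positive} if it is a $G$-translate of a tuple $(\infty,u_1,\dots,u_{k-1})$ with $u_1<\dots<u_{k-1}$. A family of flags indexed by a cyclically ordered set is \emph{positive} if all its cyclically ordered tuples are positive.
\end{df}

\begin{prop}\label{prop:comp}
The positive $k$-tuples form a connected component of the space of pairwise transverse $k$-tuples. Positivity is preserved by cyclic permutations, by passing to subtuples, and by the map $(x_1,\dots,x_k)\mapsto(Jx_k,\dots,Jx_1)$.
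\end{prop}

\begin{proof}
Positive tuples are pairwise transverse because $<$ is transitive. They form a connected set because $G$, $U$ and $U^+$ are connected. A path of pairwise transverse tuples that starts at a positive tuple can be written as $g(t)(\infty,u_1(t),\dots,u_{k-1}(t))$, with the $u_i(0)$ increasing. The elements $u_i(t)^{-1}u_{i+1}(t)$ stay in $U^\times$, hence in $U^+$. This proves the first claim.

This component contains the cyclically ordered tuples of the circle. Cyclic permutations and the last map preserve the set of these tuples, so they preserve the component. Finally, any entry other than the first can be deleted by definition.
\end{proof}

\begin{df}
Let $v$ be a member of a positive family. A \emph{frame} at $v$ is an element $s\in G$ such that $s\infty=v$ and $s^{-1}x<s^{-1}y$ for all cyclically ordered triples $(v,x,y)$ of the family.
\end{df}

\begin{lem}\label{lem:frame}
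If $s\infty=v$ and $s^{-1}x<s^{-1}y$ for one such triple, then $s$ is a frame at $v$. In particular, frames exist.
\end{lem}

\begin{proof}
We may assume that the family is finite. Then there is a frame $s_0$ at $v$, and $s^{-1}s_0=ul$ with $u\in U$ and $l\in L$. For every cyclically ordered triple $(v,x,y)$, the element $(s^{-1}x)^{-1}(s^{-1}y)$ lies in the component $lU^+l^{-1}$ of $U^\times$. By assumption this component is $U^+$.
\end{proof}

\begin{lem}\label{lem:quad}
Let $C$ be a compact set of pairs $(u_1,u_2)$ in $U$ with $u_1<u_2$. If $R$ is large enough, the quadruple $(u_1,u_2,a_Rw\cdot u_1',a_Rw\cdot u_2')$ is positive for all $(u_1,u_2),(u_1',u_2')\in C$.
\end{lem}

\begin{proof}
Enlarge $C$ so that it is connected and contains the pair $(-1,1)$ of the circle. As $R\to\infty$, the flag $a_Rw\cdot u'=wa_{-R}\cdot u'$ tends to $\infty$, uniformly for $u'$ in compact subsets of $U$. So for large $R$ all these quadruples are pairwise transverse. They form a connected set that contains $(-1,1,e^R,-e^R)$, and Proposition~\ref{prop:comp} applies.
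\end{proof}

\subsection{Edges}
Two transverse flags may bound more than two positive regions, so we record one of them.

\begin{df}
An \emph{edge} is a $G$-translate $(p,q,D)$ of $\ep_0:=(\infty,0,U^+)$. It goes from $p$ to $q$, and $D$ is its \emph{diamond}. The \emph{reverse} of $\ep=g\ep_0$ is $\bar\ep:=gw\ep_0$. We also set $J\ep:=J(g)\ep_0$.
\end{df}

The stabilizer $L^+$ of $\ep_0$ is an open subgroup of $L$. Hence the space of edges $G/L^+$ is a finite covering of the space $G/L$ of transverse pairs. The reverse is well defined by \eqref{eq:opp}, and $J\ep$ is well defined because $J$ fixes $L$.

Suppose that $q$ immediately follows $p$ in a positive family. Choose a frame $s$ at $p$ with $s\cdot0=q$. The diamond of $s\ep_0$ contains all other members of the family. We call $s\ep_0$ the \emph{side} from $p$ to $q$. A diamond is a component of the set of flags transverse to $p$ and $q$, so the side is determined by $p$, $q$ and any one other member. If $\ep$ is the side from $x_1$ to $x_2$ of $(x_1,\dots,x_k)$, then by \eqref{eq:opp}
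\begin{equation}\label{eq:mirror}
\overline{J\ep}\ \text{ is the side from $Jx_2$ to $Jx_1$ of }(Jx_k,\dots,Jx_1).
\end{equation}

\begin{prop}\label{prop:glue}
Let $(p,q,x_1,\dots,x_k)$ and $(q,p,y_1,\dots,y_m)$ be positive. Then the tuple $(p,y_1,\dots,y_m,q,x_1,\dots,x_k)$ is positive if and only if the side from $p$ to $q$ of the first tuple is the reverse of the side from $q$ to $p$ of the second.
\end{prop}

\begin{proof}
We may assume that the first side is $\ep_0$, so that $0<x_1<\dots<x_k$. By Lemma~\ref{lem:frame}, the long tuple is positive if and only if $y_1<\dots<y_m<0$. By the same lemma, applied to $(\infty,y_1,\dots,y_m,0)$, this is equivalent to $y_m<0$. By \eqref{eq:opp}, this says that the second side is $\bar\ep_0$.
\end{proof}

\begin{df}
An element $\gamma\in G$ is \emph{loxodromic} if it fixes a transverse pair $(\gamma^-,\gamma^+)$ and its derivative at $\gamma^+$ has spectral radius less than one.
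\end{df}

If $(\gamma^-,\gamma^+)=(\infty,0)$, this means that $\gamma\in L$ contracts $U$. So $\gamma^+$ attracts an open dense set and is determined by $\gamma$. Since $\g_{-k}$ is dual to $\g_k$, the inverse is loxodromic with $(\gamma^{-1})^+=\gamma^-$. Thus $\gamma^-$ is also determined by $\gamma$.

\section{Positive surfaces in a lattice}\label{sec:surf}
From now on $\Gamma<G$ is an irreducible cocompact lattice. In this section we define the cone of boundaries and give the construction of positive surfaces that is used in the rest of the paper.

\subsection{Curves and surfaces}
\begin{df}
A \emph{curve} is a $\Gamma$-conjugacy class of pairs $(\gamma,\ep)$, where $\gamma\in\Gamma$ is loxodromic and $\ep$ is a $\gamma$-invariant edge from $\gamma^-$ to $\gamma^+$. The \emph{reverse} of $c=(\gamma,\ep)$ is $\bar c=(\gamma^{-1},\bar\ep)$. We denote by $\cV$ the real vector space generated by the curves, subject to the relations $\bar c=-c$.
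\end{df}

For each $\gamma$ there are only finitely many choices of $\ep$.

\begin{df}\label{df:surface}
Let $\Sigma$ be a compact connected oriented surface with $\partial\Sigma\neq\varnothing$ and $\chi(\Sigma)<0$. Give it a hyperbolic metric with geodesic boundary. Let $\Lambda$ be the cyclically ordered set of endpoints of the boundary geodesics of the universal cover. A homomorphism $\rho\colon\pi_1\Sigma\to\Gamma$ makes $\Sigma$ a \emph{positive surface} if
\begin{itemize}
\item $\rho(b)$ is loxodromic for every element $b$ that represents a boundary component;
\item the map $\Lambda\to\F$ that sends the attracting and repelling points of each such $b$ to $\rho(b)^+$ and $\rho(b)^-$ is a positive family.
\end{itemize}
\end{df}

The definition does not depend on the metric. Orient the boundary with the surface on its left. Each boundary geodesic gives a side of the positive family, and this side is invariant under the holonomy of the geodesic. So each boundary component defines a curve. We write $\partial\Sigma\in\cV$ for the sum of these curves.

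\begin{df}
The \emph{cone of boundaries} $\cP\subset\cV$ is the set of finite linear combinations, with non-negative real coefficients, of boundaries of positive surfaces.
\end{df}

\begin{prop}\label{prop:closed}
If $\Sigma$ is a positive surface and $-\partial\Sigma\in\cP$, then the conclusion of Theorem~\ref{thm:close} holds for $\Sigma$.
\end{prop}

\begin{proof}
The relation $\partial\Sigma+\sum\lambda_i\partial\Sigma_i=0$, with $\lambda_i>0$, is a linear system with integer coefficients. So it has a positive rational solution. Clear denominators and multiply by two. We obtain a finite collection of positive surfaces, including $\Sigma$, in whose boundary every curve occurs an even number of times and as often as its reverse.

Pair the boundary components so that paired components define reverse curves. Choose metrics in which all boundary components have length one, and glue. Glue the flat $\Gamma$-bundles by elements of $\Gamma$ that conjugate one pair $(\gamma,\ep)$ to the reverse of the other. Let $S$ be the component containing a copy of $\Sigma$, and let $\rho\colon\pi_1S\to\Gamma$ be its holonomy.

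The universal cover of $S$ is a tree of universal covers of the parts. Their positive families fit together to a $\rho$-equivariant map on the endpoints of the lifts of the gluing curves. Adjacent families have reverse sides along their common geodesic. Applying Proposition~\ref{prop:glue} by induction on finite subtrees, we see that the whole family is positive.
\end{proof}

\subsection{Polygons and crowns}
\begin{df}
Let $k\ge3$.
\begin{enumerate}
\item A \emph{polygon} with $k$ spikes is a positive tuple $(v_i)_{i\in\Z/k}$.
\item A \emph{crown} with $k$ spikes over a curve $(\gamma,\ep)$ is a sequence $(v_i)_{i\in\Z}$ with $v_{i+k}=\gamma^{-1}v_i$, such that the family $\gamma^-,\gamma^+,\dots,v_{-1},v_0,v_1,\dots$ is positive and has $\ep$ as a side.
\item A \emph{piece} is a polygon or a crown together with a frame $s_i$ at each $v_i$. For a crown we require $s_{i+k}=\gamma^{-1}s_i$. The \emph{shape} of the piece is the family $(s_0^{-1}s_i)_i$.
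\end{enumerate}
\end{df}

We call the $v_i$ \emph{spikes}, and we often refer to a spike by its frame. Topologically a polygon is an oriented disc with $k$ marked boundary points. A crown describes the universal cover of an annulus with $k$ marked points on one boundary circle.

\begin{lem}\label{lem:crown}
Over every curve there is a crown with any given number $k\ge3$ of spikes.
\end{lem}

\begin{proof}
After conjugating in $G$ we have $\ep=\ep_0$. Then $\gamma$ acts on $U$ as a contracting automorphism that preserves the order. The elements $\gamma^j(n_k)$ tend to $\Id$ exponentially fast, so the limit
$$v_0:=\lim_{j\to\infty}\gamma^j(n_k)\cdots\gamma^2(n_k)\,\gamma(n_k)$$
exists. It lies in $\overline{U^+}\,U^+$, which is contained in $U^+$ because $U^+$ is an open semigroup. It satisfies $\gamma(v_0n_k)=v_0$. Put $v_i=v_0n_i$ for $0\le i\le k$ and extend by $v_{i+k}=\gamma^{-1}v_i$. Then $0<v_i<v_{i+1}$ for all $i$.
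\end{proof}

\subsection{Joining pieces}
Take finitely many pieces and group their spikes in pairs, using the spikes $v_0,\dots,v_{k-1}$ in the case of a crown. For each pair $(s,s')$ choose an element $g\in\Gamma$, and assign $g^{-1}$ to $(s',s)$. Attach a band for each pair, respecting orientations, and assume that the resulting surface $\Sigma$ is connected. Since each piece has at least three spikes, $\chi(\Sigma)<0$.

The universal cover of $\Sigma$ is a tree $\cT$ of pieces, which we develop as follows. If the spike $s$ of $X$ is paired with the spike $s'$ of $X'$, then next to a translate $\delta X$, $\delta\in\Gamma$, across its spike $\delta s$, we place $\delta gX'$. This is equivariant for a homomorphism $\rho\colon\pi_1\Sigma\to\Gamma$. A boundary line that enters a piece at the spike $v_i$ runs along the side from $v_i$ to $v_{i+1}$ and leaves at $v_{i+1}$.

Given a symmetric neighborhood $O$ of $\Id$ in $G$, we put
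$$B_R:=O\,a_Rw\,O .$$
This set is invariant under inversion. We say that a joint \emph{has length $R$} if $s^{-1}gs'\in B_R$. The next statement is a ping-pong lemma, related to the Schottky groups of Burelle and Treib \cite{BT}.

\begin{prop}\label{prop:join}
Let $\cK$ consist of finitely many shapes of crowns and a compact set of shapes of polygons. There are a closed ball $N$ around $\infty$ in $\F$ and a compact symmetric neighborhood $O$ of $\Id$, both $J$-invariant, and a number $R_0$, such that the following holds for pieces with shapes in $\cK$.
\begin{enumerate}
\item The family of a piece remains positive if each $v_i$ is moved within $s_iN$. In particular, the side from $v_i$ to $v_{i+1}$ extends uniquely to a continuous family of edges over $s_iN\times s_{i+1}N$. We say that these edges are \emph{near} this side.
\item If all joints have length at least $R_0$, then $(\Sigma,\rho)$ is a positive surface. Its boundary consists of the curves of the crowns and of curves that cross bands. The edge of a boundary line that crosses bands is near every side along which the line runs.
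\end{enumerate}
\end{prop}

\begin{proof}
1. \emph{Choice of the constants.} Fix a $J$-invariant Riemannian metric on $\F$. Statement (1) holds for every sufficiently small convex ball $N$. For polygons this follows from compactness. For a crown with $\ep=\ep_0$, the conditions $0<v_i<v_{i+1}$ are open, and there are finitely many of them up to $\gamma$.

For a spike $s$, let $s_-$ and $s_+$ be the previous and the next spike of the same piece. Let $Y_s$ be the union of the sets $s''N$ over the spikes $s''\ne s$ of this piece, together with $\gamma^\pm$ if the piece is a crown. In a crown these sets accumulate only at $\gamma^\pm$. So by (1), uniformly over $\cK$:
\begin{itemize}
\item the sets $s^{-1}Y_s$ lie in a compact subset of $U$;
\item the pairs $(s^{-1}y_+,s^{-1}y_-)$ with $y_\pm\in s_\pm N$ lie in a compact set of increasing pairs.
\end{itemize}
Choose $O$ so small that both statements remain true after applying elements of $O$, and that $O\cdot\infty$ lies in the interior of $N$.

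Two spikes that are joined in $\cT$ satisfy $s'=s\,o\,a_Rw\,o'$ with $o,o'\in O$. As $R\to\infty$, the map $a_Rw$ converges to the constant $\infty$ in the $C^1$ topology on compact subsets of $U$. Together with Lemma~\ref{lem:quad}, this gives $R_0$ such that for $R\ge R_0$:
\begin{enumerate}
\item[(a)] $Y_{s'}\subset sN$;
\item[(b)] the elements $s^{-1}s'_\pm$ map $N$ into itself, with derivative of norm at most $1/2$;
\item[(c)] $(y_+,y_-,z_+,z_-)$ is positive for all $y_\pm\in s_\pm N$ and $z_\pm\in s'_\pm N$.
\end{enumerate}
The same holds with $s$ and $s'$ exchanged.

2. \emph{Finite subtrees.} Let $\cT'\subset\cT$ be a finite subtree. Choose a point of $sN$ for each spike $s$ of $\cT'$ that is not joined within $\cT'$, and add the points $\gamma^\pm$ of the crowns of $\cT'$. We claim that this family is positive for the cyclic order given by the planar structure.

For one piece this is (1). Otherwise cut $\cT'$ at a joint $(s,s')$. Complete the two resulting families by the points $v=s\infty$ and $v'=s'\infty$, respectively. They are positive by induction. Let $y_\mp$ be the members just before and after $v$ in the first family, and $z_\mp$ those just before and after $v'$ in the second. Repeated use of (a) gives $y_\pm\in s_\pm N$ and $z_\pm\in s'_\pm N$. So the quadruple $(y_+,y_-,z_+,z_-)$ is positive by (c).

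Both $v$ and $z_+$ lie in the connected set $sN$, all of whose points are transverse to $y_\pm$. Hence the quadruple and the triple $(y_+,y_-,v)$ have the same side from $y_+$ to $y_-$. By Proposition~\ref{prop:glue}, we can replace $v$ by $z_+,z_-$ in the first family and keep positivity. In the same way, the quadruple and the triple $(z_+,z_-,v')$ have the same side from $z_+$ to $z_-$. So we can insert the remaining members of the second family, other than $v'$, between $z_+$ and $z_-$. This proves the claim.

3. \emph{The boundary.} Consider a boundary line that crosses bands, with holonomy $\gamma$. Let $t_j$, $j\in\Z$, be the spikes at which it leaves the successive pieces, so that $\gamma t_j=t_{j+m}$ for some $m\ge1$. By (b), the sets $t_jN$ decrease and $t_0^{-1}\gamma t_0$ is a contraction of $N$. Hence $\bigcap_j t_jN$ is a fixed point of $\gamma$, at which the derivative has spectral radius less than one. We assign it to the forward endpoint of the line, and we treat the backward endpoint in the same way. To the endpoints of the remaining boundary lines we assign the points $\gamma^\pm$ of the crowns.

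Since $k\ge3$, the two lines that cross a band leave the next piece at different spikes. So for any finite subset of $\Lambda$ there is a finite subtree that contains the crowns concerned, and which the remaining rays leave at distinct spikes. By Step 2, the map $\Lambda\to\F$ is positive. In particular the two fixed points found above are transverse, and $\gamma$ is loxodromic.

If a line runs along the side from $v_i$ to $v_{i+1}$, then its edge goes from a point of $s_iN$ to a point of $s_{i+1}N$, and its diamond meets $s_{i+2}N$. So it is near that side. The edge of the inner boundary line of a crown is the given one, because both diamonds meet $s_0N$.
\end{proof}

\subsection{Existence of joints}
Normalize Haar measure so that $\Gamma\bs G$ has volume one. We use exponential mixing in the following form. It combines the decay of matrix coefficients \cite[\S3]{KlM} with the strong spectral gap of irreducible lattices \cite{KS}.

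\begin{fact}\label{fact:mix}
There are $C,\kappa>0$ and an integer $r$ such that for all $f_1,f_2\in C^\infty(\Gamma\bs G)$ and $t\ge0$,
$$\Big|\int f_1(z)f_2(za_t)\,dz-\int f_1\int f_2\Big|\le Ce^{-\kappa t}\|f_1\|_{C^r}\|f_2\|_{C^r}.$$
\end{fact}

Let $\alpha$ be a smooth probability density on $G$ with support in $O$. We denote by $\alpha_R$ the density of $o\,a_Rw\,o'$, where $o$ and $o'$ are independent with density $\alpha$. It is supported in $B_R$.

\begin{cor}\label{cor:count}
Uniformly in $x,y\in G$,
$$\sum_{g\in\Gamma}\alpha_R(x^{-1}gy)=1+\mathrm O(e^{-\kappa R}).$$
In particular, for every $O$ and all large $R$, the set $\Gamma\cap xB_Ry^{-1}$ is non-empty for all $x,y\in G$.
\end{cor}

\begin{proof}
Put $f_1(z)=\sum_{g\in\Gamma}\alpha(x^{-1}gz)$ and $f_2(z)=\sum_{g\in\Gamma}\alpha(wz^{-1}gy)$. The sum in the statement equals $\int_{\Gamma\bs G}f_1(z)f_2(za_R)\,dz$. Both functions have integral one. They depend only on $\Gamma x$ and $\Gamma y$, so their $C^r$ norms are bounded by cocompactness.
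\end{proof}

\section{Reduction to finitely many curves}\label{sec:finite}
In this section we exchange a long curve for curves from a fixed finite set. It is essential that this set does not depend on the compact set $Q$ below.

\begin{df}
Let $Q\subset L$ be compact and $t>0$. A curve has \emph{type $(Q,t)$} if it is represented by $(x\,la_{-t}\,x^{-1},\,x\ep_0)$ for some $x\in G$ and $l\in Q$.
\end{df}

\begin{prop}\label{prop:finite}
There is a finite set $\cS$ of curves with the following property. Let $Q\subset L$ be compact and let $t$ be large enough, depending on $Q$. Then every curve of type $(Q,t)$ is a boundary component of a positive surface with at most $t$ other boundary components, all of which lie in $\cS$.
\end{prop}

\begin{proof}
1. \emph{Constants.} Fix a compact symmetric neighborhood $M$ of $\Id$ in $L^+$ that generates $L^+$. Fix $r\in\PSL(2,\R)$ with $r\infty=1$. For $l\in L^+$, the elements $\Id$, $lw$ and $r$ are frames at the spikes of the triangle $(\infty,0,1)$. For $lw$ this holds because $wl^{-1}\cdot1<0=wl^{-1}\cdot\infty$ by \eqref{eq:opp}. Call this piece $\Delta(l)$.

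Apply Proposition~\ref{prop:join} to the shapes of the pieces $\Delta(l)$, $l\in M$, to obtain $O$ and $R_0$. By Corollary~\ref{cor:count} there is $T\ge\max(R_0,1)$ such that any two frames can be connected by a joint of length $T$. None of these choices depends on $Q$.

2. \emph{Triangles along the curve.} Let $(\gamma,\ep)=(x_0la_{-t}x_0^{-1},x_0\ep_0)$ be a curve with $l\in Q$. Then $l\in L^+$, because $\gamma$ fixes $\ep$. Put $m=\lfloor t/T\rfloor$ and $\tau=t/m$. If $t$ is large, then $m\ge3$, $T\le\tau\le2T$, and $Q\cap L^+\subset M^m$. Write $l=l_1\cdots l_m$ with $l_j\in M$, and set
$$x_j:=x_{j-1}l_ja_{-\tau},\qquad \Delta_j:=x_{j-1}\Delta(l_j)\qquad(1\le j\le m).$$
Then $x_m=\gamma x_0$, and every $\Delta_j$ has $\ep$ as a side. Join the second spike of $\Delta_j$ to the first spike of $\Delta_{j+1}$ by the element $\Id$, and the second spike of $\Delta_m$ to the first spike of $\Delta_1$ by $\gamma$. These joints have length $\tau$, because
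$$(x_{j-1}l_jw)^{-1}x_j=a_\tau w.$$

3. \emph{The remaining spikes.} Triangulate an $m$-gon by a zigzag of diagonals, and add the cone over its boundary. This is a triangulation of the sphere in which the apex has degree $m$ and the other $m$ vertices have degree at most five. Its dual is a trivalent ribbon graph, with one boundary component for each vertex of the triangulation.

Put $\Delta_1,\dots,\Delta_m$ at the vertices of the dual cycle around the apex, and orient the sphere so that the cyclic orders of their spikes agree with the ribbon structure. Put a copy of $\Delta(\Id)$ at each of the other $m-2$ vertices. Realize the remaining dual edges by joints of length $T$. By Proposition~\ref{prop:join} we obtain a positive surface.

The boundary component of the apex has holonomy $\gamma$. Its edge is near $\ep$ and has the same endpoints as $\ep$, so it is $\ep$. Each of the other $m\le t$ boundary components crosses at most five bands. So its holonomy is conjugate in $G$ to a product of at most five elements of $\bigcup_{T\le R\le2T}B_R$ and at most five elements $s_i^{-1}s_{i+1}$ of the shapes. These products lie in a compact set $C$ that does not depend on $Q$, $t$ or the curve.

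Write $G=\Gamma D$ with $D$ compact. An element of $\Gamma$ that is conjugate in $G$ into $C$ is conjugate in $\Gamma$ into the finite set $\Gamma\cap DCD^{-1}$. We take for $\cS$ the set of curves with holonomy in this finite set.
\end{proof}

\section{Random pairs of pants}\label{sec:pants}
In this section we show that the expected boundary of a random pair of pants can be cancelled by other positive pants, up to an exponentially small error.

\subsection{Pants and their cuffs}
Fix two triangles $\Delta=(v_1,v_2,v_3)$ and $\Delta'=(v_3',v_2',v_1')$, with frames $s_i$ at $v_i$ and $s_i'$ at $v_i'$. The \emph{mirror} of a triangle is obtained by applying $J$ to its spikes and frames and reversing their order. It is again a piece, because $J$ reverses the order of $U$. Let $\cK$ be a finite set of shapes that contains those of $\Delta$, $\Delta'$ and their mirrors. Let $N$, $O$ and $R_0$ be given by Proposition~\ref{prop:join}.

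Let $R\ge R_0$, $x,y\in G$ and $\mathbf g=(g_1,g_2,g_3)\in\Gamma^3$ satisfy $(xs_i)^{-1}g_i\,(ys_i')\in B_R$ for all $i$. Joining $x\Delta$ to $y\Delta'$ by these elements gives a positive pair of pants $\Pi(x,y,\mathbf g)$. The boundary line along the side from $xv_i$ to $xv_{i+1}$ passes through $x\Delta$, $g_{i+1}y\Delta'$ and $g_{i+1}g_i^{-1}x\Delta$. So the corresponding boundary curve, or \emph{cuff}, has holonomy
\begin{equation}\label{eq:cuff}
g_{i+1}g_i^{-1},
\end{equation}
and its edge is the unique edge near this side that joins the two fixed points. The cuff therefore depends only on $x$ and on the holonomy, and it is locally constant in $x$.

\begin{lem}\label{lem:type}
There is a compact set $Q\subset L$ such that, for large $R$, all cuffs of the pants $\Pi(x,y,\mathbf g)$ and all their reverses have type $(Q,2R)$.
\end{lem}

\begin{proof}
In this proof, \emph{bounded} means contained in a compact set that depends only on $\cK$, $N$ and $O$. Consider a boundary line with holonomy $\gamma$, and a joint $(s,s')$ that it crosses from $s$ to $s'$. Write $s'=s\,o\,a_Rw\,o'$. Since $\gamma^-\in s_-N$ and $\gamma^+\in s'_+N$, we have
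$$\gamma^-=so\,u\cdot0,\qquad\gamma^+=so\,a_Rw\,u'\cdot0$$
with bounded $u,u'\in U$. The elements $a_{-R}u^{-1}a_R$ tend uniformly to $\Id$. So for large $R$ there is a bounded $\bar u\in wUw$ with $\bar u\cdot\infty=(a_{-R}u^{-1}a_R)\,wu'\cdot0$. Put
$$f:=so\,u\,a_R\bar u\,a_{-R}.$$
Then $f\cdot0=\gamma^-$ and $f\cdot\infty=\gamma^+$. Moreover both of the following elements are bounded:
$$s^{-1}f=o\,u\,(a_R\bar u\,a_{-R}),\qquad s'^{-1}fa_R=o'^{-1}w\,(a_{-R}u\,a_R)\,\bar u .$$

Let $f_0$, $f_1$ and $f_2=\gamma f_0$ be such elements for three consecutive joints of the line. Then $f_ja_R$ and $f_{j+1}$ differ by bounded factors from two frames of the same triangle, and both send $(0,\infty)$ to $(\gamma^-,\gamma^+)$. So $(f_ja_R)^{-1}f_{j+1}$ is a bounded element of $L$. It follows that $f_0^{-1}\gamma f_0=la_{2R}$ with $l\in L$ bounded.

The edge of the line is $f_0wl_1\ep_0$ and its reverse is $f_0l_2\ep_0$, where $l_1,l_2$ belong to a fixed finite set of representatives of $L/L^+$. Conjugating $\gamma$ by $f_0wl_1$ and $\gamma^{-1}$ by $f_0l_2$ gives the claim.
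\end{proof}

\subsection{Almost cancellation}
Fix a smooth probability density $\beta$ with support in the interior of $O$. By Corollary~\ref{cor:count}, the following definition makes sense for large $R$.

\begin{df}
A \emph{random joint} of length $R$ between the frames $s$ and $s'$ is a random element of $\Gamma$ whose law is proportional to $g\mapsto\beta_R(s^{-1}gs')$.
\end{df}

\begin{prop}\label{prop:cancel}
Let $g_1,g_2,g_3$ be independent, where $g_i$ is a random joint of length $R$ between $s_i$ and $s_i'$. There is a compact set $Q\subset L$ such that for all large $R$ we have
$$\sum_c\lambda_c\,c-\E\big[\partial\Pi(\Id,\Id,\mathbf g)\big]\in\cP$$
for some finite sum with $\lambda_c\ge0$ and $\sum_c\lambda_c=\mathrm O(e^{-\kappa R})$, in which every $\bar c$ has type $(Q,2R)$.
\end{prop}

\begin{proof}
Choose a smooth $J$-invariant probability density $\alpha$, supported in $O$ and positive on the support of $\beta$. Then $\alpha_R$ is $J$-invariant. Put
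$$W(x,y,\mathbf g):=\prod_{i=1}^3\alpha_R(s_i^{-1}x^{-1}g_iys_i'),\qquad
b_R:=\int_{(\Gamma\bs G)^2}\ \sum_{\mathbf g\in\Gamma^3}W(x,y,\mathbf g)\,\partial\Pi(x,y,\mathbf g)\,dx\,dy .$$
The integrand is well defined, because the terms are invariant under $(x,y,g_i)\mapsto(\delta x,\delta'y,\delta g_i\delta'^{-1})$ for $\delta,\delta'\in\Gamma$. For $x,y$ in a bounded fundamental domain only finitely many $\mathbf g$, and so finitely many boundaries, occur. Hence $b_R\in\cP$. Define $b_R^J\in\cP$ in the same way from the mirrors of $\Delta$ and $\Delta'$.

1. \emph{The random pants occur in $b_R$.} There is $\delta_0>0$ such that $\alpha(oz)\ge\delta_0\beta(z)$ and $\alpha(zo)\ge\delta_0\beta(z)$ for all $z\in G$ and all $o$ close to $\Id$. Consequently $\alpha_R(ozo')\ge\delta_0^2\beta_R(z)$ for all $R$ and $z$, and all $o,o'$ close to $\Id$. So there is a connected neighborhood $O_1$ of $\Id$, independent of $R$ and embedded in $\Gamma\bs G$, such that
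$$W(x,y,\mathbf g)\ge\delta_0^6\prod_i\beta_R(s_i^{-1}g_is_i')\qquad\text{for }x,y\in O_1 .$$
If the right side is non-zero, then $\Pi(x,y,\mathbf g)$ is defined on all of $O_1\times O_1$, and its boundary is constant there. The total mass of $g\mapsto\beta_R(s_i^{-1}gs_i')$ tends to one. So there is $\mu>0$ such that for large $R$
\begin{equation}\label{eq:dom}
b_R-\mu\,\E\big[\partial\Pi(\Id,\Id,\mathbf g)\big]\in\cP .
\end{equation}

2. \emph{The main term.} Consider the contribution to $b_R$ of the cuffs along the side from $v_1$ to $v_2$. These cuffs do not depend on $g_3$. By Corollary~\ref{cor:count}, the sum over $g_3$ is $1+\mathrm O(e^{-\kappa R})$, and the sums over $g_1$ and $g_2$ are bounded. So replacing the sum over $g_3$ by $1$ changes the contribution by a combination of cuffs whose coefficients have total absolute value $\mathrm O(e^{-\kappa R})$.

In the remaining expression substitute $\gamma=g_2g_1^{-1}$, and combine the sum over $g_1$ with the integral over $y$. Let $E$ be the set of edges near the side from $v_1$ to $v_2$, and put
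$$\Psi(g):=\int_G\alpha_R(s_1^{-1}zs_1')\,\alpha_R(s_2^{-1}gzs_2')\,dz .$$
We obtain the integral over $x\in\Gamma\bs G$ of the sum of all pairs $(\gamma,\ep)$, weighted by $\Psi(x^{-1}\gamma x)\mathbf 1_E(x^{-1}\ep)$. Grouping the pairs into conjugacy classes, we write this as $\sum_cm(c)\,c$, where
$$m(c):=\int_{\Gamma_c\bs G}\Psi(x^{-1}\gamma x)\,\mathbf 1_E(x^{-1}\ep)\,dx .$$
Here $(\gamma,\ep)$ represents $c$, and $\Gamma_c$ is the stabilizer of this pair in $\Gamma$.

3. \emph{The mirror term.} Now consider the contribution to $b_R^J$ of the cuffs along the side from $Jv_2$ to $Jv_1$. Their reverses have holonomy $g_2g_1^{-1}$. By \eqref{eq:mirror} and the $J$-invariance of $N$, the reverses of the edges near this side form the set $JE$. The function $\Psi$ is replaced by $\Psi\circ J$. So, up to an error of the same kind as before, this contribution is $-\sum_cm^J(c)\,c$ with
$$m^J(c):=\int_{\Gamma_c\bs G}\Psi\big(J(x^{-1}\gamma x)\big)\,\mathbf 1_E\big(J(x^{-1}\ep)\big)\,dx .$$

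We claim that $m^J(c)=m(c)$. Write $\ep=x_0\ep_0$ and $\gamma=x_0lx_0^{-1}$ with $l\in L^+$, and substitute $x=x_0z$. Both integrals are then taken over $H\bs G$, where $H=x_0^{-1}\Gamma_cx_0\subset L^+$. Since $J$ fixes $L$ pointwise,
$$J(z^{-1}lz)=J(z)^{-1}l\,J(z),\qquad J(z^{-1}\ep_0)=J(z)^{-1}\ep_0,$$
and $z\mapsto J(z)$ descends to a measure preserving involution of $H\bs G$. It takes one integrand to the other, which proves the claim.

4. \emph{Conclusion.} The same argument applies to the other two sides. So $b_R+b_R^J$ is a combination of cuffs whose coefficients have total absolute value $\mathrm O(e^{-\kappa R})$. We make the coefficients non-negative by reversing curves. Lemma~\ref{lem:type}, applied to the triangles and to their mirrors, provides $Q$. By \eqref{eq:dom}, the sum $\mu^{-1}(b_R+b_R^J)$ has the required properties.
\end{proof}

\section{Closed positive surfaces}\label{sec:close}
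In this section we prove Theorems~\ref{thm:close} and~\ref{thm:exist}.

\subsection{Doubling a positive surface}
We first place two copies of a given positive surface inside a union of random pants.

\begin{lem}\label{lem:triang}
A compact connected oriented surface with boundary and negative Euler characteristic can be cut into triangles so that all vertices lie on the boundary, each boundary component contains at least three vertices, and each triangle has three distinct vertices.
\end{lem}

\begin{proof}
Write the surface as a disc with $r\ge2$ bands, attached along $2r$ disjoint closed arcs of its boundary. The $4r$ endpoints of the arcs make the disc a polygon and each band a quadrilateral, all with distinct vertices. Cut these by diagonals. Gluing another triangle to a boundary side adds a vertex and does not change the surface.
\end{proof}

\begin{prop}\label{prop:double}
Let $\cS$ be as in Proposition~\ref{prop:finite}. For every positive surface $(\Sigma,\rho)$ there are vectors $\eta_R\in\Span(\cS)$, defined for large $R$, such that
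$$\eta_R-\partial\Sigma\in\cP\qquad\text{and}\qquad\lim_{R\to\infty}\eta_R=0 .$$
\end{prop}

\begin{proof}
1. \emph{Adding crowns.} Let $\hat\Sigma$ be $\Sigma$ with a collar attached to each boundary component, and put $\pi=\pi_1\Sigma$. Triangulate $\hat\Sigma$ by Lemma~\ref{lem:triang}. For each boundary curve $c$ of $\Sigma$, choose by Lemma~\ref{lem:crown} a crown over $\bar c$ with one spike for each vertex on the corresponding collar.

This assigns a flag $v_i$ to each vertex $i$ of the universal cover of $\hat\Sigma$, equivariantly for $\rho$. By Proposition~\ref{prop:glue}, the $v_i$ and the flags of $\Lambda$ together form a positive family. The group $\pi$ acts freely on the vertices, so we can choose frames $s_i$ at $v_i$ for this family with $s_{hi}=\rho(h)s_i$ for $h\in\pi$. Every triangle and every crown now becomes a piece.

2. \emph{The second copy.} The surface $\Sigma$ has an orientation reversing homeomorphism. Composing $\rho$ with it gives $\rho'\colon\pi\to\Gamma$, which makes $\Sigma$ with the \emph{opposite} orientation a positive surface, again with boundary $\partial\Sigma\in\cV$. Repeat Step 1 for $\rho'$ with the same triangulation. We obtain $\rho'$-equivariant flags $v_i'$ and frames $s_i'$, indexed by the same vertices and positive for the opposite cyclic order.

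Let $\cK$ be the finite set of the shapes of all these crowns and triangles and of the mirrors of the triangles. Fix $N$, $O$, $R_0$ and $\beta$ for $\cK$, and let $R$ be large.

For one vertex $i$ in each $\pi$-orbit, choose independently a random joint $g_i$ of length $R$ between $s_i$ and $s_i'$. Extend this by
\begin{equation}\label{eq:equiv}
g_{hi}:=\rho(h)\,g_i\,\rho'(h)^{-1}\qquad(h\in\pi).
\end{equation}
Then every $g_i$ is a random joint between $s_i$ and $s_i'$.

3. \emph{Pants.} Let $\tau=(i,j,k)$ be a positively oriented triangle of the universal cover. Joining $(v_i,v_j,v_k)$ to $(v_k',v_j',v_i')$ by $g_i,g_j,g_k$ gives a pair of pants $\Pi_\tau$. By \eqref{eq:cuff}, its cuff $c_{ij}$ along the side $ij$ has holonomy $g_jg_i^{-1}$, and its edge is near the side from $v_i$ to $v_j$. By \eqref{eq:equiv}, this curve depends only on the $\pi$-orbit of the oriented side.

Suppose that two triangles share the side $ij$. By Proposition~\ref{prop:glue}, they induce reverse edges on it. These edges remain reverse to each other when their endpoints move in $s_iN\times s_jN$. So $c_{ji}=\bar c_{ij}$. Summing over the triangles of $\hat\Sigma$, we get
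$$\sum_\tau\partial\Pi_\tau=\sum_{ij\subset\partial\hat\Sigma}c_{ij}.$$

4. \emph{Ladders.} For each collar $C$ we have two crowns, one with spikes $v_i$ and one with spikes $v_i'$. Join them by the elements $g_i$ to obtain a positive surface $\Sigma_C$. By \eqref{eq:equiv}, the piece placed across any spike $v_i$ of the first crown is the translate of the second crown by $g_i$. The two crowns carry opposite cyclic orders. So, as in \eqref{eq:cuff}, the boundary line along a side $ij$ has holonomy $g_jg_i^{-1}$. The crown and the triangle adjacent to $ij$ have the same side from $v_i$ to $v_j$, because both belong to one positive family. Hence this boundary curve is $c_{ij}$.

The remaining boundary curves of the surfaces $\Sigma_C$ are those of the crowns, and they add up to $-2\partial\Sigma$. Comparing with Step 3, we find
$$\sum_\tau\partial\Pi_\tau-2\,\partial\Sigma=\sum_C\partial\Sigma_C\in\cP .$$

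5. \emph{Averaging.} We take expectations, which are finite convex combinations. The vertices of a triangle lie in three different $\pi$-orbits, so its three joints are independent. Hence Proposition~\ref{prop:cancel} applies to each $\Pi_\tau$. Adding the results gives
$$\sum_c\lambda_c\,c-2\,\partial\Sigma\in\cP,\qquad\lambda_c\ge0,\qquad\sum_c\lambda_c=\mathrm O(e^{-\kappa R}),$$
where every $\bar c$ has type $(Q,2R)$ for a compact set $Q$ independent of $R$.

By Proposition~\ref{prop:finite}, for large $R$ and each $c$ there is a sum $\theta_c$ of at most $2R$ curves of $\cS$ with $\theta_c-c\in\cP$. Therefore $\sum_c\lambda_c\theta_c-2\partial\Sigma\in\cP$. We put $\eta_R=\frac12\sum_c\lambda_c\theta_c$. Its coefficients are $\mathrm O(Re^{-\kappa R})$.
\end{proof}

\subsection{The cone of boundaries is a subspace}
\begin{theorem}\label{thm:subspace}
For every positive surface $\Sigma$ we have $-\partial\Sigma\in\cP$.
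\end{theorem}

\begin{proof}
Let $\cV_0\subset\cV$ be the finite-dimensional space spanned by $\cS$ and $\partial\Sigma$, and put $\cP_0=\cP\cap\cV_0$. Any $p\in\cP_0$ is a non-negative combination of boundaries of positive surfaces. Applying Proposition~\ref{prop:double} to each of these surfaces, we find $\eta_R\in\Span(\cS)$ with $\eta_R\to0$ and $\eta_R-p\in\cP$. The vector $\eta_R-p$ lies in $\cV_0$, hence in $\cP_0$. So $-p$ lies in the closure of $\cP_0$.

It follows that this closure is a convex cone invariant under negation, that is, a linear subspace. A convex subset of a finite-dimensional space contains the relative interior of its closure. So $\cP_0$ is equal to this subspace. Since it contains $\partial\Sigma$, it contains $-\partial\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
Combine Theorem~\ref{thm:subspace} with Proposition~\ref{prop:closed}.
\end{proof}

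\subsection{Zariski density}
\begin{lem}\label{lem:dense}
For all $s,s'\in G$, and all $O$ and $R_0$, the set $\Gamma\cap\bigcup_{R\ge R_0}sB_Rs'^{-1}$ is Zariski dense in $G$.
\end{lem}

\begin{proof}
Let $f$ be a polynomial in the entries of the adjoint representation that does not vanish identically on $G$. We can write
$$f(s\,o\,a_Rw\,o's'^{-1})=\sum_{n\le d}f_n(o,o')\,e^{nR},$$
a finite sum in which the $f_n$ are analytic on $G\times G$ and $f_d\not\equiv0$. Choose non-empty open sets $O_1,O_2\subset O$ such that $|f_d|$ is bounded away from zero on $O_1\times O_2$. For large $R$, the function $f$ has no zero on $sO_1a_RwO_2s'^{-1}$. By Corollary~\ref{cor:count}, this set meets $\Gamma$.
\end{proof}

\begin{theorem}\label{thm:curve}
For every curve $(\gamma,\ep)$ there is a positive representation of a closed surface group into $\Gamma$ whose image is Zariski dense and contains $\gamma$.
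\end{theorem}

\begin{proof}
Let $k=\dim G$. Take a crown with $2k$ spikes over the curve, choose frames, and group the spikes in $k$ pairs. Any choice of sufficiently long joints $g_1,\dots,g_k$ gives a positive surface whose holonomy group is generated by $\gamma,g_1,\dots,g_k$. By Lemma~\ref{lem:dense}, each $g_j$ can be chosen from a Zariski dense set.

We choose them in turn. Let $\mathfrak h_j$ be the Lie algebra of the Zariski closure of $\langle\gamma,g_1,\dots,g_j\rangle$. Suppose that $\mathfrak h_j\neq\g$. The corresponding connected subgroup contains a non-trivial power of $\gamma$, whereas an irreducible lattice meets every proper connected normal subgroup of $G$ trivially. So $\mathfrak h_j$ is not an ideal. We can therefore choose $g_{j+1}$ outside its normalizer, and then $\dim\mathfrak h_{j+1}>\dim\mathfrak h_j$. Thus $\mathfrak h_k=\g$. Now apply Theorem~\ref{thm:close}.
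\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Positive pants exist by Proposition~\ref{prop:join} and Corollary~\ref{cor:count}, so $\Gamma$ contains loxodromic elements. Any loxodromic $\gamma\in\Gamma$ permutes the finitely many edges from $\gamma^-$ to $\gamma^+$. So a non-trivial power of $\gamma$ defines a curve, and Theorem~\ref{thm:curve} applies.
\end{proof}

\section{Realizations in Hermitian and split groups}\label{sec:ex}
In this section we spell out the results for the two classical families. If $G$ is simple, our positive tuples are positive in the sense of \cite{GW,GLW}. The representations of Theorem~\ref{thm:exist} are then $\Theta$-positive. By \cite{GLW} they are $\Theta$-Anosov, and they have a continuous positive equivariant map on the whole circle.

\subsection{Hermitian groups of tube type}
Here $\F$ is the Shilov boundary, and the positive triples are the triples of maximal Maslov index. A representation with a continuous equivariant map that sends cyclically ordered triples to such triples is maximal \cite{BIW}. This proves Theorem~\ref{thm:classical}(2). In other words, the Milnor--Wood inequality for the Toledo invariant is attained by a closed surface in every cocompact lattice.

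\begin{ex}
Let $A$ be $\Mat(n,\R)$, $\Mat(n,\CC)$ or $\Mat(n,\HH)$, with $n\ge2$ and with $\sigma$ the conjugate transpose. Let $G$ be the adjoint group of $\Sp_2(A,\sigma)$. In the notation of \cite{ABRRW}, $\F$ is the space of isotropic $A$-lines, and
$$U=A^\sigma,\qquad U^\times=(A^\sigma)^\times,\qquad U^+=A^\sigma_+ .$$
The automorphism $J$ is conjugation by $\diag(1,-1)$. The group $L$ is the image of $A^\times$ and acts by $b\mapsto ab\sigma(a)$. It preserves the cone, so $L^+=L$, and an edge is just an ordered pair of transverse isotropic lines.
\end{ex}

Theorem~\ref{thm:curve} now gives the following.

\begin{cor}
Let $\Gamma$ be a cocompact lattice in one of these groups. Suppose that $\gamma\in\Gamma$ is conjugate in $G$ to the image of $\diag(a,\sigma(a)^{-1})$, where $a\in A^\times$ and $a^m\to0$ as $m\to\infty$. Then $\gamma$ lies in a Zariski dense maximal closed surface subgroup of $\Gamma$.
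\end{cor}

\subsection{Split groups}
Here $\F$ is the full flag variety and $U^+$ is Lusztig's totally positive semigroup. A representation with a continuous positive equivariant map is a Hitchin representation \cite{FG}. This proves Theorem~\ref{thm:classical}(1). For $\PSL(n,\R)$, the positive diagonal matrices lie in $L^+$, and Theorem~\ref{thm:curve} gives the following.

\begin{cor}
Let $\Gamma<\PSL(n,\R)$ be a cocompact lattice. Every element of $\Gamma$ that is represented by a matrix with $n$ distinct positive eigenvalues lies in a Zariski dense Hitchin closed surface subgroup of $\Gamma$.
\end{cor}

\begin{rem}
A cocompact lattice in a linear simple group, such as $\SL(n,\R)$, $\Sp(2n,\R)$ or $\SO^*(4n)$ with $n\ge2$, has a torsion-free subgroup of finite index. This subgroup embeds as a cocompact lattice in the adjoint group. So Theorem~\ref{thm:classical} also holds for these groups.
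\end{rem}

\begin{thebibliography}{99}

\bibitem{ABRRW} D.~Alessandrini, A.~Berenstein, V.~Retakh, E.~Rogozinnikov and A.~Wienhard, \emph{Symplectic groups over noncommutative algebras}, Selecta Math. (N.S.) \textbf{28} (2022).

\bibitem{Aud1} J.~Audibert, \emph{Zariski-dense Hitchin representations in uniform lattices}, arXiv preprint, 2023.

\bibitem{Aud2} J.~Audibert, \emph{Maximal representations in lattices of the symplectic group}, arXiv preprint, 2023.

\bibitem{BGLPW} J.~Beyrer, O.~Guichard, F.~Labourie, B.~Pozzetti and A.~Wienhard, \emph{Positivity, cross-ratios, photons, and the Collar Lemma}, arXiv:2409.06294.

\bibitem{Bow} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009), 3021--3054.

\bibitem{BT} J.-P.~Burelle and N.~Treib, \emph{Schottky groups and maximal representations}, Geom. Dedicata \textbf{195} (2018), 215--239.

\bibitem{BIW} M.~Burger, A.~Iozzi and A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. (2) \textbf{172} (2010), 517--566.

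\bibitem{Cal} D.~Calegari, \emph{Faces of the scl norm ball}, Geom. Topol. \textbf{13} (2009), 1313--1336.

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 1--211.

\bibitem{GLW} O.~Guichard, F.~Labourie and A.~Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem{GW} O.~Guichard and A.~Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. \textbf{239} (2025), 707--799.

\bibitem{Ham} U.~Hamenst\"adt, \emph{Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. \textbf{25} (2015), 815--859.

\bibitem{KLM} J.~Kahn, F.~Labourie and S.~Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. \textbf{232} (2024), 79--220.

\bibitem{KM1} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. (2) \textbf{175} (2012), 1127--1190.

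\bibitem{KM2} J.~Kahn and V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. (2) \textbf{182} (2015), 1--72.

\bibitem{KR} J.~Kahn and Z.~Rao, \emph{Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$}, arXiv preprint.

\bibitem{KS} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\PSL(2,\R)$}, J. Eur. Math. Soc. \textbf{11} (2009), 283--313.

\bibitem{KlM} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999), 451--494.

\bibitem{LR} D.~Long and A.~Reid, \emph{Thin surface subgroups in cocompact lattices in $\SL(3,\R)$}, Illinois J. Math. \textbf{60} (2016), 39--53.

\bibitem{LRT} D.~Long, A.~Reid and M.~Thistlethwaite, \emph{Zariski dense surface subgroups in $\SL(3,\Z)$}, Geom. Topol. \textbf{15} (2011), 1--9.

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

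\end{thebibliography}

\end{document}
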